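# Uniform-in-time propagation of chaos for hard potentials without angular cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kac's particle system approximates the spatially homogeneous Boltzmann equation uniformly in time, for non-cutoff hard potentials with any angular singularity $0<\nu<2$. Convergence requires only finite energy. With sixteen moments the rate is polynomial. For every inverse-power hard potential it is the central limit rate $N^{-1/2}$ in Zolotarev's metric. The main step is an exponential contraction estimate for the Boltzmann flow on all probability measures of given momentum and energy. This estimate also gives uniqueness for every initial measure of finite energy.

## 1. Introduction

### 1.1. Setting

Fix $\gamma,\nu\in(0,2)$ and a measurable function $\beta$ on $(0,\pi/2]$ such that
$$c_0\theta^{-1-\nu}\le\beta(\theta)\le c_0^{-1}\theta^{-1-\nu},\qquad \lim_{\theta\to0}\theta^{1+\nu}\beta(\theta)\ \text{exists}.$$
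The collision kernel is $|v-v_*|^\gamma b(\cos\theta)$, where $\beta=2\pi b\sin\theta$. The limit is assumed only in order to quote [MWY]. Inverse-power hard potentials have $\gamma=1-2\nu>0$, hence $\nu<1/2$.

For $v,v_*\in\mathbb R^3$ put $z=v-v_*$, $r=|z|$ and $k=z/r$. For a unit vector $\omega\perp k$ put
$$\sigma=k\cos\theta+\omega\sin\theta,\qquad a=\tfrac12(r\sigma-z),\qquad v'=v+a,\qquad v_*'=v_*-a.$$
An overline denotes the average over $\omega$. Thus $|a|=r\sin(\theta/2)$ and $\overline a=-z\sin^2(\theta/2)$. Define
$$\Delta_\theta\psi=\overline{\psi(v')+\psi(v'_*)}-\psi(v)-\psi(v_*),\qquad A\psi=r^\gamma\int_0^{\pi/2}\Delta_\theta\psi\,\beta\,d\theta .$$
Both are symmetric in $(v,v_*)$. Taylor's formula gives
$$|\Delta_\theta\psi|\le \min\big(4\|\psi\|_\infty,\ \|\nabla^2\psi\|_\infty r^2\theta^2\big).\tag{1}$$
Matrices carry the operator norm. We write $m_p(\mu)=\int|v|^pd\mu$ and $\langle v\rangle=(1+|v|^2)^{1/2}$.

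A **solution** is a weakly continuous curve of probability measures with $m_2(f_t)\le m_2(f_0)<\infty$ such that, for all $\psi\in C_b^2$,
$$\langle\psi,f_t\rangle=\langle\psi,f_0\rangle+\frac12\int_0^t\langle A\psi,f_s\otimes f_s\rangle\,ds,\tag{2}$$
the integral converging absolutely in $(s,v,v_*)$.

Let $\mathcal S$ be the set of probability measures with mean $0$ and $m_2=1$, and let $\mathcal M\in\mathcal S$ be the Maxwellian. Translation and scaling reduce every non-Dirac datum to $\mathcal S$. On $\mathcal S$ we use Zolotarev's metric
$$\zeta(\mu,\mu')=\sup\{\langle\psi,\mu-\mu'\rangle:\ \psi\in C^2,\ \|\nabla^2\psi\|_\infty\le1\}.$$
It dominates Toscani's metric $\sup_\xi|\hat\mu-\hat\mu'|/|\xi|^2$.

In **Kac's process** $(V^1_t,\dots,V^N_t)$, $N\ge2$, each unordered pair collides at rate $N^{-1}r^\gamma\beta(\theta)d\theta$, with $\omega$ uniform. We allow any càdlàg solution of the corresponding martingale problem that conserves momentum and energy. Such solutions exist by [EK, Theorem 4.5.4], and we do not need their uniqueness. Put $\mu_t^N=N^{-1}\sum_i\delta_{V_t^i}$.

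### 1.2. Best previous results

*Propagation of chaos.* Mischler and Mouhot [MM] proved uniform-in-time propagation of chaos for hard spheres and Maxwell molecules. They asked for the optimal rates of chaos and of $N$-uniform relaxation. Their rates were improved in [N, H1] for hard spheres and in [CF] for Maxwell molecules.

For non-cutoff hard potentials, the results known to me hold on bounded time intervals and require $\nu<1$. Heydecker [H2] obtained a logarithmic rate under high polynomial moments. Liu, Xu and Zhang [LXZ] obtained a rate of essentially $N^{-1/3}$ for $\mathbb EW_2^2$ under exponential moments, where $W_2$ is the quadratic Wasserstein distance. See [LXZ2] for a recent account.

*Uniqueness.* Finite energy suffices with cutoff [MW, LM] and for Maxwell molecules [TV]. For non-cutoff hard potentials, uniqueness was known for regular data [DM, He]. For measure data it was known when $\nu<1$, under an exponential moment [FM] or a sufficiently high polynomial moment [H2]. The hard-potential result of [FG] allows $\nu\ge1$ but regularizes the factor $r^\gamma$.

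### 1.3. New results

Unless stated otherwise, the constants $c,C,\lambda>0$ depend only on the kernel. Put
$$\varepsilon_N=\begin{cases}N^{-1/2},&\nu<1/2,\\ N^{-1/2}\log N,&\nu=1/2,\\ N^{-(2-\nu)/3},&\nu>1/2.\end{cases}$$

**Theorem A.** Let $f$ be the solution with datum $f_0\in\mathcal S$.

1. If $\mu_0^N\in\mathcal S$ almost surely, then for all $t\ge0$,
$$\mathbb E\zeta(\mu_t^N,f_t)\le Ce^{-\lambda t}\,\mathbb E\zeta(\mu_0^N,f_0)+C\varepsilon_N\,\mathbb Em_{16}(\mu_0^N).$$
2. If $\mu_0^N\in\mathcal S$ and $\mathbb E\zeta(\mu_0^N,f_0)\to0$, then $\sup_{t\ge0}\mathbb E\zeta(\mu_t^N,f_t)\to0$. No higher moment is needed.
3. For every initial law with $\mu_0^N\in\mathcal S$, we have $\mathbb E\zeta(\mu_t^N,\mathcal M)\le C(e^{-\lambda t}+\varepsilon_N)$.
4. If the initial velocities are independent with law $f_0$, and $m_{16}(f_0)<\infty$, then
$$\sup_{t\ge0}\mathbb EW_2^2(\mu^N_t,f_t)\le C(f_0)\,\varepsilon_N.$$

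**Theorem B.** Every $\mu\in\mathcal S$ is the datum of exactly one solution $S_t\mu$. It stays in $\mathcal S$, and
$$\zeta(S_t\mu,S_t\mu')\le Ce^{-\lambda t}\zeta(\mu,\mu')\qquad(\mu,\mu'\in\mathcal S,\ t\ge0).$$

Since $\varepsilon_N=o(N^{-1/3})$ for every $\nu<1$, Theorem A(4) improves the rate, the time range and the moment assumption of [LXZ] in the same metric. In the metric $\zeta$, the rate $N^{-1/2}$ cannot be improved even for independent samples. I do not claim optimality in $W_2$, or for $\nu\ge1/2$. The constant $\lambda$ is obtained by compactness.

### 1.4. Method and quoted results

The starting point is the idea of Morimoto, Wang and Yang [MWY] that Toscani's metric remains usable when $\gamma\ne0$. They truncate the kernel, add a multiple of the identity to obtain positivity, and prove a Lipschitz estimate in that metric. They then remove the truncation using second-order cancellation and Povzner inequalities. Their Lipschitz constant depends on the truncation, so the limit yields existence but no stability.

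We follow this scheme with plane waves replaced by all functions of bounded Hessian. This class admits a maximum principle that is uniform in the truncation. The passage to particles uses Norris's linearization [N].

We quote three results.

* **(Q1)** [MWY, Theorems 1.2 and 1.4]. For every $\mu\in\mathcal S$ there is a solution with datum $\mu$ that has a Schwartz density for $t\ge1$. Their solutions satisfy $m_{2+\gamma-\epsilon}\in L^1_{\rm loc}([0,\infty))$ for small $\epsilon>0$ [MWY, §4], so (2) converges absolutely by (1).
* **(Q2)** [Ar, V]. For a kernel with bounded total collision rate and a Schwartz datum, there is a global solution that conserves mass, momentum and energy, propagates moments, and satisfies the $H$-theorem.
* **(Q3)** [CIP, V]. The continuous collision invariants are the linear combinations of $1,v,|v|^2$. A probability density of finite energy with $g'g_*'=gg_*$ almost everywhere is Maxwellian.

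## 2. The metric and the moments

**Lemma 1.** On $\mathcal S$ we have $\frac14W_2^2\le\zeta\le\min(1,W_2)$. In particular, $\zeta$ metrizes weak convergence on $\mathcal S$.

The lower bound is due to Bołbotowski and Bouchitté [BB]. We include a proof.

*Proof.* In the definition of $\zeta$ we may take $\psi(0)=0$ and $\nabla\psi(0)=0$. Then $|\psi(x)|\le|x|^2/2$ and $|\psi(x)-\psi(y)|\le\frac12|x-y|(|x|+|y|)$. These give the upper bounds.

An optimal coupling is supported on $\{y\in\partial\varphi(x)\}$ for a lower semicontinuous convex function $\varphi$. The Moreau envelope $E$ of $\varphi$ satisfies $0\le\nabla^2E\le I$, and $\nabla E(x+y)=y$ on that set. Hence $u(p)=\frac12E(2p)-\frac12|p|^2$ has a 1-Lipschitz gradient, and $\nabla u(\frac{x+y}2)=\frac{y-x}2$. It follows that $u(y)-u(x)\ge\frac14|y-x|^2$. Integrate against the coupling and mollify $u$. ∎

Fix from now on
$$\delta=\tfrac14\min(\gamma,2-\nu),\qquad p_*=2+\gamma-2\delta.$$
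The next lemma is a version of the Povzner argument of [MW, MWY] that applies to every solution.

**Lemma 2.** Every solution with $f_0\in\mathcal S$ stays in $\mathcal S$ and satisfies
$$m_4(f_t)\le C(1+t^{-2/\gamma}),\qquad m_4(f_t)\le m_4(f_0)+Ct,\qquad m_{p_*}(f_t)\le C(1+t^{-1+2\delta/\gamma}).\tag3$$
Moreover, for compactly supported $\mu\in\mathcal S$ and integers $\ell\ge2$,
$$\tfrac12\langle A|v|^{2\ell},\mu\otimes\mu\rangle\le C_\ell-c_\ell\, m_{2\ell}(\mu)^{1+\gamma/(2\ell-2)}.\tag4$$

*Proof.* By symmetry consider $x=|v|^2\ge y=|v_*|^2$. Put $\alpha=\sin^2(\theta/2)$. For a suitable azimuthal angle $\phi$,
$$|v'|^2=Y+Z\cos\phi,\qquad |v_*'|^2=Y_*-Z\cos\phi,$$
where $Y=(1-\alpha)x+\alpha y$, $Y_*=\alpha x+(1-\alpha)y$ and $Z^2\le xy\theta^2$.

The quantity $Y^\ell+Y_*^\ell-x^\ell-y^\ell$ is nonpositive, and it is at most $-c\theta^2x^\ell$ when $x\ge4y$. The terms involving $Z$ contribute at most $C\theta^2x^{\ell-1}y$ after averaging. Since $\mu(y\le2)\ge1/2$, the left side of (4) is at most $C+Cm_{2\ell-2+\gamma}-cm_{2\ell+\gamma}$. Young's and Hölder's inequalities give (4).

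For a general solution use
$$\Psi_R(x)=Rx-R^2(1-e^{-x/R}),\qquad \psi_R(v)=\Psi_R(|v|^2).$$
The derivative $\Psi_R'$ is concave, increasing, zero at $0$, and at most $\min(x,R)$. Therefore, for $h\ge-Y$,
$$\Psi_R(Y+h)-\Psi_R(Y)-h\Psi_R'(Y)\le \tfrac12h^2\min(1,R/Y).$$
Since $Y\ge Y_*\ge\alpha x$, this gives
$$\Delta_\theta\psi_R\le-R^2e^{-y/R}\big(1-e^{-\alpha(x-y)/R}\big)\big(1-e^{-(1-\alpha)(x-y)/R}\big)+Cy\min(\theta^2x,R).$$
Put $J_R(v)=|v|^\gamma\int\min(\theta^2|v|^2,R)\beta\,d\theta$. For $R\ge8$ and $x\ge y$ we obtain
$$A\psi_R\le J_R(v)\big[Cy-c\,\mathbf 1_{\{y\le2,\ x\ge8\}}\min(x,R)\big].\tag5$$

Choose $R_1\ge8$ with $cR_1\ge4C$, and let $R\ge R_1$. Then $A\psi_R\le-2CJ_R$ on $\{y\le2,\ x\ge R_1\}$. The function $A\psi_R$ is integrable, because $\psi_R-R|v|^2\in C_b^2$ and $A|v|^2=0$. Hence $\langle J_R,f_t\rangle$ is locally integrable in time. We may therefore integrate (5) in (2), which gives
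$$\langle\psi_R,f_t-f_s\rangle+R\big(m_2(f_s)-m_2(f_t)\big)+c\int_s^t\!\int_{|v|^2\le R}|v|^{4+\gamma}df_u\,du\le C(t-s).\tag6$$
Take $s=0$, divide by $R$ and let $R\to\infty$. This shows that $m_2(f_t)\ge1$, so energy is conserved.

For $2\le p\le4$ we have $\psi_R\le R^{2-p/2}|v|^p$. Multiply (6) by $R^{(p-4-\epsilon)/2}$ and sum over dyadic $R$. For small $\epsilon>0$, this shows that
$$m_p(f_s)<\infty\quad\Longrightarrow\quad\int_s^tm_{p+\gamma-\epsilon}(f_u)\,du<\infty.$$
Starting from $p=2$ and iterating finitely often, we find arbitrarily small $s$ with $m_4(f_s)<\infty$. Whenever $m_4(f_s)<\infty$, letting $R\to\infty$ in (6) gives
$$m_4(f_t)+c\int_s^tm_4(f_u)^{1+\gamma/2}du\le m_4(f_s)+C(t-s).$$
ODE comparison and the inequality $m_p\le m_4^{(p-2)/2}$ prove (3).

Finally, test (2) with $v_i$ times a smooth cutoff at radius $R$. For $\max(1,\nu)<p<2$, estimate (1) gives $|A\psi|\le CR^{1-p}r^{p+\gamma}$. Since $m_{p+\gamma}(f_t)$ is locally integrable, letting $R\to\infty$ proves conservation of momentum. ∎

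By cutoff and dominated convergence, (2) extends to all $C^2$ functions with bounded Hessian on any time interval where $m_4$ is bounded.

## 3. A maximum principle for the Hessian

For $n\ge1$ put
$$\Phi_n(r)=\frac{r^\gamma}{1+r^\gamma/n},\qquad\beta_n=\min(\beta,n),\qquad A_n\psi=\Phi_n(r)\int\Delta_\theta\psi\,\beta_n\,d\theta,\qquad\Lambda=2n^2.$$
The function $\Phi_n$ is increasing, $\Phi_n(2r)\le4\Phi_n(r)$, and $r|\Phi_n'|+r^2|\Phi_n''|\le C\Phi_n$. Also $\Phi_n\int\beta_n\le\Lambda$. Since $2+\gamma<4$, there are numbers $\iota_n\downarrow0$ such that
$$|(A-A_n)\psi|\le\iota_n\|\nabla^2\psi\|_\infty(1+r^4).\tag7$$
Constants below are independent of $n$ unless they carry a subscript $n$.

In this section $\psi\in C^2$ and $H=\nabla^2\psi$ satisfies $|H|\le1$. The vector $e$ is a unit vector, and $\partial_e$ acts on $v$.

Let $v\neq v_*$, and identify a plane containing $z$ and $e$ with $\mathbb C$. Let $g(t)$ be multiplication by $1+te/z$ on this plane and by $|1+te/z|$ on its normal. This is a similarity sending $z$ to $z+te$. Consequently
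$$\Delta_\theta\psi(v+te,v_*)=\overline{\psi(v+te+g(t)a)+\psi(v_*-g(t)a)}-\psi(v+te)-\psi(v_*).$$
The matrix $T=g'(0)$ is a scalar plus an antisymmetric matrix. It satisfies $Tz=e$ and $|T|\le1/r$, and we have $|g''(0)|\le1/r^2$. Put
$$\xi=e+Ta=\tfrac12(e+rT\sigma),\qquad\xi_*=-Ta=\tfrac12(e-rT\sigma),\qquad P=\nabla\psi(v')-\nabla\psi(v'_*).$$
Then $|\xi|^2+|\xi_*|^2\le1$. Differentiation gives
$$\partial_e\Delta_\theta\psi=\overline{\partial_e\psi(v')}-\partial_e\psi(v)+\overline{P\cdot Ta},\tag8$$
$$\partial_e^2\Delta_\theta\psi=\overline{H(v')(\xi,\xi)+H(v_*')(\xi_*,\xi_*)}-H(v)(e,e)+\overline{P\cdot g''(0)a}.\tag9$$
For any matrix $Q$ independent of $\omega$, we have $|\overline{P\cdot Qa}|\le|Q|(2|a|^2+r|\overline a|)$. So the last terms of (8) and (9) are $O(r\theta^2)$ and $O(\theta^2)$ respectively. In particular,
$$|\nabla_v^i(\Phi_n\Delta_\theta\psi)|\le C\Phi_n(r)(r\theta)^{2-i}\qquad(i=0,1,2).\tag{10}$$
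These bounds vanish as $r\to0$, so $A_n\psi(\cdot,v_*)$ is $C^2$ on all of $\mathbb R^3$. By symmetry, the same statements hold in $v_*$.

**Lemma 3.** There are $c_1,C_1>0$, $\eta\in(0,1)$ and $n_0$ such that, for $n\ge n_0$,
$$\partial_e^2A_n\psi\le\Lambda\big(1-\partial_e^2\psi(v)\big)+C_1\Phi_n(r).$$
If $|\psi|\le\eta r^2$ on $B(v,2r)$, then $C_1$ can be replaced by $-c_1$.

*Proof.* The case $r=0$ is trivial. Otherwise $\partial_e^2A_n\psi\le\Phi_n\int E\beta_n\,d\theta$, where
$$E(\theta)=\partial_e^2\Delta_\theta\psi+Cr^{-1}|\partial_e\Delta_\theta\psi|+Cr^{-2}|\Delta_\theta\psi|.$$
Put $G=I-H$, so that $0\le G\le2I$, and put $q(\theta)=\overline{G(v')(e,e)}$. Note that $q(0)=1-\partial_e^2\psi(v)$.

*Small angles.* Expand $\xi=e+Ta$ in (9) and apply the Cauchy–Schwarz inequality for the form $G$. Since $e\cdot T\overline a=O(\theta^2)$,
$$\partial_e^2\Delta_\theta\psi\le q(0)-q(\theta)+C\theta\sqrt{q(\theta)}+C\theta^2.$$
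We have $|\partial_\theta v'|=r/2$ and $\overline{\partial_\theta v'}=-\frac12z\sin\theta$. Hence
$$\Big|\frac d{d\theta}\overline{\partial_e\psi(v')}\Big|=\Big|e\cdot\overline{\partial_\theta v'}-\overline{G(v')(e,\partial_\theta v')}\Big|\le Cr\big(\theta+\sqrt{q(\theta)}\big).$$
Together with (1) and (8), this yields
$$E(\theta)\le q(0)-\tfrac12q(\theta)+C\theta^2+C\int_0^\theta\sqrt q .$$

Let $\theta_n=n^{-1/(1+\nu)}$ and $\Theta_n(\theta)=\int_\theta^{\pi/2}\beta_n$. Then $\beta_n\asymp(\theta\vee\theta_n)^{-1-\nu}$ and $\Theta_n^2/\beta_n\le C(\theta\vee\theta_n)^{1-\nu}$. Use Fubini's theorem and the inequality $C\Theta_n\sqrt q\le\frac12\beta_nq+C'\Theta_n^2/\beta_n$. For $\theta_n\le\theta_0\le\pi/2$ we get
$$\int_0^{\theta_0}\big(E-q(0)\big)\beta_n\,d\theta\le C\theta_0^{2-\nu}.\tag{11}$$
The choice $\theta_0=\pi/2$ proves the first assertion.

*Large angles.* Assume that $|\psi|\le\eta r^2$ on $B(v,2r)$. A centered difference with step $\sqrt\eta\,r$ gives $|\nabla\psi|\le2\sqrt\eta\,r$ on the closed ball $B(v,r)$. By (8), (9) and $|\xi|^2+|\xi_*|^2\le1$,
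$$E(\theta)\le q(0)-\overline{G(v')(\xi,\xi)}+C\sqrt\eta.\tag{12}$$

Fix $\omega$ and write $\dot\sigma=\partial_\theta\sigma$. Since $T$ is a scalar plus an antisymmetric matrix, $rT\sigma\cdot\dot\sigma=rTk\cdot\omega=e\cdot\omega$. Therefore
$$2\xi\cdot\dot\sigma=(1+\cos\theta)\,e\cdot\omega-\sin\theta\ e\cdot k.$$
Integration by parts, with $|\xi|\le1$ and $|\partial_\theta\xi|\le1/2$, gives
$$\int_{\pi/4}^{\pi/2}H(v')(\xi,\dot\sigma)\,d\theta=\frac2r\int_{\pi/4}^{\pi/2}\xi\cdot\partial_\theta[\nabla\psi(v')]\,d\theta=O(\sqrt\eta).$$
Thus, for absolute constants $b_1,b_2>0$,
$$\int_{\pi/4}^{\pi/2}G(v')(\xi,\dot\sigma)\,d\theta=b_1\,e\cdot\omega-b_2\,e\cdot k+O(\sqrt\eta).$$
The mean square over $\omega$ of the main term is at least $\min(b_1^2/2,b_2^2)$. Also $G(\xi,\dot\sigma)^2\le2G(\xi,\xi)$. So for all small $\eta$,
$$\int_{\pi/4}^{\pi/2}\overline{G(v')(\xi,\xi)}\,\beta_n\,d\theta\ge3c_1,$$
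where $c_1>0$ is independent of $\eta$ and $n$.

Choose $\theta_0\le\pi/4$ so that the right side of (11) is at most $c_1$. Next choose $\eta$ so that the last term of (12) contributes at most $c_1$ to the integral over $[\theta_0,\pi/2]$. Finally choose $n_0$ with $\theta_{n_0}\le\theta_0$. Adding the two ranges of angles proves the second assertion. ∎

## 4. The dual equation and uniqueness

Let $n\ge n_0$. For $F\in\mathcal S$ define
$$L_F\psi(v)=\int A_n\psi(v,v_*)\,F(dv_*),\qquad\mathcal L_F\psi=L_F\psi-L_F\psi(0).$$
Let $w(v)=2\langle v\rangle^2-\langle v\rangle^{2-\delta}$. This weight has bounded Hessian, and $\langle v\rangle^2\le w\le2\langle v\rangle^2$. Let $X$ be the Banach space of $C^2$ functions with finite norm
$$\|\psi\|=\max\big(\|\psi/w\|_\infty,\ K^{-1}\|\nabla^2\psi\|_\infty\big).$$
By (10), for fixed $n$ the operators $\mathcal L_F$ are bounded on $X$, uniformly in $F\in\mathcal S$.

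**Proposition 4.** One can choose $K\ge1$, independently of $n$, so that for $0<\tau\le1/\Lambda$,
$$\|\psi+\tau\mathcal L_F\psi\|\le\big(1+C\tau\,m_{p_*}(F)\big)\|\psi\|.$$

*Proof.* Let $\|\psi\|\le1$.

*The Hessian.* Let $r_0\in(0,1/4]$ and $K=8/(\eta r_0^2)$. If $r\ge r_0\langle v\rangle$, then $w\le8r^2/r_0^2$ on $B(v,2r)$. In that case the second part of Lemma 3 applies to $\psi/K$.

The remaining $v_*$ have $F$-measure at most $C\langle v\rangle^{-2}$ by Chebyshev's inequality. They satisfy $\Phi_n(r)\le r_0^\gamma\langle v\rangle^\gamma$. Hence
$$\partial_e^2L_F\psi\le\Lambda(K-\partial_e^2\psi)-c_1K\,\Phi_n*F+CKr_0^\gamma,$$
where $\Phi_n*F(v)=\int\Phi_n(r)F(dv_*)$ and $C$ does not depend on $r_0$. Put $\kappa=\inf_v\Phi_1*\mathcal M>0$. Fix $r_0$, and hence $K$, so that
$$\partial_e^2L_F\psi\le\Lambda(K-\partial_e^2\psi)-c_1K\big(\Phi_n*F-\kappa/4\big).\tag{13}$$

*The size.* If $|v_*|\le|v|$, then (10) gives
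$$\begin{aligned}|A_n\psi(v,v_*)-A_n\psi(v,0)|&\le C\Phi_n(|v|)\int\min(|v|^2\theta^2,|v||v_*|\theta)\,\beta\,d\theta\\&\le C\Phi_n(|v|)\,|v|^{2-2\delta}|v_*|^{2\delta}.\end{aligned}$$
The last expression also bounds $|A_n\psi(0,v_*)|$. When $|v_*|>|v|$, exchange the two variables. Integrating against $F$, we obtain
$$|\mathcal L_F\psi(v)-A_n\psi(v,0)|\le C\Phi_n(|v|)|v|^{2-2\delta}+C|v|^{2\delta}m_{p_*}(F).\tag{14}$$

Now take $v_*=0$ and $|v|\ge1$. With $x=|v|^2$ and $\alpha=\sin^2(\theta/2)$, we have $|v'|^2=(1-\alpha)x$ and $|v_*'|^2=\alpha x$. Write $w=W(|v|^2)$. Since $W''$ is positive and decreasing,
$$\Delta_\theta w(v,0)\le-\alpha(1-\alpha)x^2W''(x)\le-c\theta^2|v|^{2-\delta}.$$
The function $u=w-\psi$ is nonnegative, and $u(0)$, $\nabla u(0)$ and $\nabla^2u$ are bounded by $C$. Therefore
$$\overline{u(v')}-u(v)\ge-u(v),\qquad\overline{u(v_*')}-u(0)\ge-C\min(1,\theta^2|v|^2).$$
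It follows that
$$A_n\psi(v,0)\le\Lambda u(v)+\Phi_n(|v|)\big(C|v|^\nu-c|v|^{2-\delta}\big).$$
Combine this with (14), noting that $\nu<2-2\delta$. There is $R_0\ge1$ such that, for $|v|\ge R_0$,
$$\mathcal L_F\psi\le\Lambda(w-\psi)-c\,\Phi_n(|v|)|v|^{2-\delta}+C|v|^{2\delta}m_{p_*}(F).\tag{15}$$
For $|v|\le R_0$, estimates (10) and (14) give $|\mathcal L_F\psi|\le Cm_{p_*}(F)$.

Apply these bounds and (13) to $\pm\psi$. Since $\tau\Lambda\le1$ and $m_{p_*}\ge1$, the proposition follows. ∎

Let $(F_s)$ be a measurable curve in $\mathcal S$. Picard iteration, with integrals taken pointwise in $v$, solves
$$\psi_s=\psi+\int_s^t\mathcal L_{F_u}\psi_u\,du\qquad(s\le t).\tag{16}$$
The solution is Lipschitz in $s$ with values in $X$. If $\bar F$ is the average of $F$ over $[s-\tau,s]$, then $\psi_{s-\tau}=\psi_s+\tau\mathcal L_{\bar F}\psi_s+O_n(\tau^2)$. Iterating Proposition 4 and letting $\tau\to0$ gives, uniformly in $n$,
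$$\|\psi_s\|\le\exp\Big(C\int_s^tm_{p_*}(F_u)\,du\Big)\|\psi\|.\tag{17}$$

**Proposition 5.** Any two solutions with data in $\mathcal S$ satisfy $\zeta(f_t,g_t)\le Ce^{Ct}\zeta(f_0,g_0)$.

*Proof.* Put $h=f-g$ and $F=(f+g)/2$. By the symmetry of $A\varphi$, for $\varphi\in X$ and almost every $u>0$,
$$\frac d{du}\langle\varphi,h_u\rangle=\langle A\varphi,h_u\otimes F_u\rangle.$$
Take $\psi$ with $\|\nabla^2\psi\|_\infty\le1$, $\psi(0)=0$ and $\nabla\psi(0)=0$, so that $\|\psi\|\le1$. Solve (16). Since $h_u$ annihilates constants, Fubini's theorem gives, for $0<s<t$,
$$\langle\psi,h_t\rangle=\langle\psi_s,h_s\rangle+\int_s^t\langle(A-A_n)\psi_u,h_u\otimes F_u\rangle\,du.\tag{18}$$
By (3) and (17), $\|\psi_u\|\le Ce^{Ct}$ for $0\le u\le t$. By (7), the last integral tends to zero as $n\to\infty$. Hence $\zeta(f_t,g_t)\le Ce^{Ct}\zeta(f_s,g_s)$. Let $s\to0$, using Lemma 1. ∎

Together with (Q1), this proves existence and uniqueness. It defines a semigroup $S_t$ of Lipschitz maps of $\mathcal S$ that fixes $\mathcal M$.

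## 5. Exponential contraction

By (3), there is a compact convex set $\mathcal K=\{\mu\in\mathcal S:m_4(\mu)\le C_*\}$ that contains $S_t\mathcal S$ for all $t\ge1$. Put
$$\mathcal U=\{F\in\mathcal K:\zeta(F,\mathcal M)\le\epsilon\}.$$

**Proposition 6.** There are $\epsilon,\lambda>0$ and $C_2\ge1$ such that any two solutions that stay in $\mathcal U$ on $[s,t]$ satisfy
$$\zeta(f_t,g_t)\le C_2e^{-\lambda(t-s)}\zeta(f_s,g_s).$$

*Proof.* Write $\|\cdot\|_2$ for the norm of $L^2(\mathcal M)$. Let $\Pi$ be the orthogonal projection onto the complement of the collision invariants. The usual collision symmetries give $\Pi L_{\mathcal M}=L_{\mathcal M}$ and
$$\langle\psi,L_{\mathcal M}\psi\rangle_{L^2(\mathcal M)}\le-\mathcal D(\psi),$$
where
$$\mathcal D(\psi)=\frac14\iiint\Phi_1\beta_1\,\overline{(\psi'+\psi_*'-\psi-\psi_*)^2}\,d\theta\,d\mathcal M\,d\mathcal M_* .$$

Choose a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $B(0,1/2)$ and to $1$ outside $B(0,1)$. Put $\chi_n(v)=\chi(n^{-1/\gamma}v)$. On $\Pi X$ define
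$$\widetilde L_F\psi=\Pi(L_F\psi-\chi_n\psi),\qquad\|\psi\|_*=\max(\|\psi\|,K_1\|\psi\|_2).$$
The term $\chi_n\psi$ restores the damping lost by truncating $r^\gamma$. We claim that, for suitable $K_1,\epsilon,\lambda$, all large $n$ and all sufficiently small $\tau$ (depending on $n$),
$$\|\psi+\tau\widetilde L_F\psi\|_*\le(1-\lambda\tau)\|\psi\|_*\qquad(F\in\mathcal U,\ \psi\in\Pi X).\tag{19}$$

Let $\|\psi\|_*\le1$. Below, $o(1)$ refers to the limit $n\to\infty$, $\epsilon\to0$, and is uniform in $\psi$, $F$ and $K_1$. For $l\le n$, compare $A_n$ with $A_l$ by (7), and apply (10) to $A_l\psi(v,\cdot)$. This gives
$$|L_F\psi-L_{\mathcal M}\psi|\le C\iota_l\langle v\rangle^4+C_l\epsilon.$$
Hence $\|L_F\psi-\chi_n\psi-L_{\mathcal M}\psi\|_2=o(1)$. It follows that
$$\|\widetilde L_F\psi-L_{\mathcal M}\psi\|_2=o(1),\qquad\widetilde L_F\psi=L_F\psi-\chi_n\psi-p,\tag{20}$$
where $p$ is a collision invariant with coefficients $o(1)$. We check each part of the norm.

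*The Hessian.* For small $\epsilon$ we have $\Phi_n*F\ge\Phi_1*F\ge\kappa/2$. The Hessian of $\chi_n\psi$ is bounded by $C$. It is supported where $|v|\ge n^{1/\gamma}/2$, and there $\Phi_n*F\ge cn$ for large $n$. So (13) and (20) give
$$\partial_e^2\widetilde L_F\psi\le\Lambda(K-\partial_e^2\psi)-cK.$$

*Large velocities.* Since $\delta\le\gamma$, we have $\chi_nw+\Phi_n(|v|)|v|^{2-\delta}\ge cw$ for $|v|\ge1$. Also $|L_F\psi(0)|+m_{p_*}(F)\le C$ on $\mathcal K$. By (15) and (20), there is $R_2$, independent of $K_1$, $n$ and $\epsilon$, such that
$$\widetilde L_F\psi\le(\Lambda+1)(w-\psi)-cw\qquad(|v|\ge R_2).$$

*Bounded velocities.* By the Arzelà–Ascoli theorem, we can fix $K_1$ so large that $\|\psi\|_*\le1$ implies $|\psi|\le1/2$ on $B(0,R_2)$. On this ball, $|\psi+\tau\widetilde L_F\psi|\le3w/4$ for small $\tau$.

*The $L^2$ norm.* If $K_1\|\psi\|_2\le1/2$, the required bound holds for small $\tau$. Otherwise $\mathcal D(\psi)\ge d$, where $d>0$ is independent of $\psi$. Indeed, if this failed, the Arzelà–Ascoli theorem and domination by $w$ would produce a nonzero continuous collision invariant orthogonal to $1,v,|v|^2$. This contradicts (Q3). Thus (20) gives
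$$\|\psi+\tau\widetilde L_F\psi\|_2^2\le K_1^{-2}-\tau\big(2d-o(1)\big)+C_n\tau^2.$$

These four estimates, applied to $\pm\psi$, prove (19).

Now repeat the proof of Proposition 5 with $\widetilde L_F$ in place of $\mathcal L_F$ and with terminal value $\Pi\psi$, for which $\|\Pi\psi\|_*\le C$. The operator $\widetilde L_F$ is affine in $F$ and $\mathcal U$ is convex, so (19) gives $\|\psi_s\|_*\le Ce^{-\lambda(t-s)}$. The difference $h_u$ annihilates all collision invariants. The only new term in (18) is therefore $\int_s^t\langle\chi_n\psi_u,h_u\rangle du$, which tends to zero as $n\to\infty$. ∎

**Lemma 7.** For every $\mu\in\mathcal S$, $\liminf_{t\to\infty}\zeta(S_t\mu,\mathcal M)=0$.

*Proof.* By (Q1) and uniqueness, we may assume that $\mu$ has a Schwartz density. Let $f^n$ be the solution given by (Q2) for the kernel $\Phi_n\beta_n$.

The computation in Lemma 2 gives $A_n|v|^4\le Cr^\gamma|v|^2|v_*|^2$, so $m_4(f^n_t)\le e^{Ct}m_4(\mu)$. By (1), the curves $f^n$ are equicontinuous on bounded time intervals. By (7) and $2+\gamma<4$, every limit point solves (2). Hence $f_t^n\to f_t=S_t\mu$ weakly.

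Consider the weakly lower semicontinuous functional
$$I(g)=\sup_{\varphi\in C(\mathbb R^6),\ |\varphi|\le1}\iint\Phi_1(r)\Big[\int_{\mathbb S^2}\varphi(v',v_*')\frac{d\sigma}{4\pi}-\varphi(v,v_*)\Big]g(dv)g(dv_*).$$
For a density,
$$I(g)=\iint\Phi_1\Big|\int_{\mathbb S^2} g'g_*'\frac{d\sigma}{4\pi}-gg_*\Big|\,dv\,dv_*.$$
We have $\beta_n\ge c\sin\theta$, and $g'g'_*$ is even in $\sigma$. Also $(x-y)\log(x/y)\ge2(x-y)^2/(x+y)$. By the Cauchy–Schwarz inequality, $I(f^n_t)^2$ is therefore at most $C$ times the entropy dissipation of $f_t^n$.

The $H$-theorem and lower semicontinuity now show that $f_t$ has bounded entropy and that $\int_0^\infty I(f_t)^2dt<\infty$. Along some sequence of times tending to infinity, $f_t$ thus converges to a density $g\in\mathcal K$ with $I(g)=0$. Then $gg_*$ depends only on $v+v_*$ and $r$, and (Q3) gives $g=\mathcal M$. ∎

**Proof of Theorem B.** Apply Proposition 6 with $g=\mathcal M$ and use continuity in time. A solution with $\zeta(f_s,\mathcal M)<\epsilon/(2C_2)$ at some time $s\ge1$ then stays in $\mathcal U$ afterwards.

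By Lemma 7, every datum meets this condition at some time $s$. By Proposition 5, nearby data meet it at the same time. Since $\mathcal K$ is compact and contains $S_1\mathcal S$, there is $t_*$ such that $S_t\mathcal S\subset\mathcal U$ for all $t\ge t_*$. Use Proposition 5 up to time $t_*$ and Proposition 6 afterwards. ∎

## 6. Kac's process

Write $\mu_t=\mu_t^N$ and assume that $\mu_0\in\mathcal S$. For $\varphi\in C^2$ define, pathwise,
$$M_t(\varphi)=\langle\varphi,\mu_t-\mu_0\rangle-\frac12\int_0^t\langle A\varphi,\mu_s\otimes\mu_s\rangle ds.$$
All velocities are bounded by $\sqrt N$, so this is a square-integrable martingale. Its bracket satisfies
$$\frac d{dt}\langle M(\varphi)\rangle_t=\frac1{2N}\iiint r^\gamma\beta\ \overline{(\varphi'+\varphi_*'-\varphi-\varphi_*)^2}\,d\theta\,d\mu_t\,d\mu_t.\tag{21}$$
By (4) and Jensen's inequality,
$$\mathbb Em_{2\ell}(\mu_t)\le C_\ell\min\big(\mathbb Em_{2\ell}(\mu_0),\ 1+t^{-(2\ell-2)/\gamma}\big).\tag{22}$$
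Put $\mathfrak m=\mathbb Em_{16}(\mu_0)\ge1$.

**Proposition 8.** For $0\le t\le1$, we have $\mathbb E\zeta(\mu_t,S_t\mu_0)\le C\mathfrak m\,\varepsilon_N$.

*Proof.* **Step 1: pathwise duality.** Put $f_s=S_s\mu_0$ and $F_s=(\mu_s+f_s)/2$. By (3) and (22), $\mathbb Em_4(F_s)^2\le C\mathfrak m$ for $s\le1$.

Let $\Omega=\{\sup_{s\le1}|M_s(|v|^4)|\le1\}$. Doob's inequality, (21) and (22) give $\mathbb P(\Omega^c)\le C\mathfrak m/N$. Since $\zeta\le1$, it suffices to work on $\Omega$.

On $\Omega$, the function $y(s)=m_4(\mu_s)-M_s(|v|^4)$ is absolutely continuous and satisfies $0\le y\le2m_4(\mu_s)$. By (4), $y'\le C-cy^{1+\gamma/2}$. Hence $m_4(\mu_s)\le C(1+s^{-2/\gamma})$, and $\int_0^1m_{p_*}(F_s)ds\le C$.

Take $\|\psi\|\le1$ and solve (16). By (17), $\|\psi_s\|\le C$ on $\Omega$. The computation leading to (18) now gives
$$\langle\psi,\mu_t-f_t\rangle=M_t(\psi_t)-\int_0^tM_s(\partial_s\psi_s)\,ds+o(1)\qquad(n\to\infty).\tag{23}$$
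The function $\psi_s$ depends on the future of the process. We therefore bound the right side pathwise, independently of $n$ and $\psi$.

**Step 2: dyadic decomposition.** Let $\rho$ be a smooth even probability density supported in $B(0,1)$. Put $\rho_j=8^j\rho(2^j\cdot)$ for $j\ge0$, and $\rho_{-1}=0$. Define
$$D_j\varphi=(\rho_j-\rho_{j-1})*\varphi,\qquad\varphi_{j,x}(v)=(\rho_j+\rho_{j-1})(v-x),\qquad\lambda_j=2^{j\nu}.$$
For $\varphi\in C^2$,
$$\varphi=\sum_{j\ge0}\int D_j\varphi(x)\,\varphi_{j,x}\,dx\tag{24}$$
locally in $C^2$, because the partial sums equal $\rho_J*\rho_J*\varphi$. For $j\ge1$,
$$|D_j\varphi(x)|\le C\min\Big(\sup_{B(x,1)}|\varphi|,\ 4^{-j}\sup_{B(x,1)}|\nabla^2\varphi|\Big).$$
Apply this to $\psi_s$, and to $\Phi_n\Delta_\theta\psi_s(\cdot,v_*)$ using (10). Since $\int\min(\theta^2,4^{-j})\beta\,d\theta\le C4^{-j}\lambda_j$, we obtain on $\Omega$
$$|D_j\psi_s(x)|\le C4^{-j}\langle x\rangle^2,\qquad|D_j\partial_s\psi_s(x)|\le C4^{-j}\lambda_j\langle x\rangle^4m_4(F_s).\tag{25}$$
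For $j=0$ these follow directly from the growth bounds.

Define the stochastic convolutions
$$Y_s^{j,x}=\int_0^se^{-\lambda_j(s-u)}dM_u(\varphi_{j,x}),\qquad Z_j(s)=\int\langle x\rangle^4|Y_s^{j,x}|\,dx.$$
Equivalently, $Y^{j,x}$ is defined pathwise by $M_s(\varphi_{j,x})=Y_s^{j,x}+\lambda_j\int_0^sY_u^{j,x}du$. For every Lipschitz function $d(s)$, integration by parts gives
$$d(t)M_t(\varphi_{j,x})-\int_0^td'(s)M_s(\varphi_{j,x})\,ds=d(t)Y_t^{j,x}+\int_0^t(\lambda_jd-d')\,Y_s^{j,x}ds.$$

The functionals $M_s$, $s\le1$, are uniformly bounded on $C^2(B(0,2\sqrt N))$, so we may insert (24) in (23). Take $d(s)=D_j\psi_s(x)$ and use (25). After letting $n\to\infty$ and taking the supremum over $\psi$, we get
$$\mathbf 1_\Omega\,\zeta(\mu_t,f_t)\le C\sum_{j\ge0}2^{-j(2-\nu)}\Big(Z_j(t)+\int_0^tm_4(F_s)Z_j(s)\,ds\Big).\tag{26}$$

**Step 3: the noise.** We show that
$$\mathbb EZ_j(s)^2\le C\mathfrak m\min(1,8^j/N).\tag{27}$$
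Put $U=1+|v|+|v_*|$ and $\varphi=\varphi_{j,x}$. Taylor's formula with integral remainder, and the support of $\rho$, give
$$\int\langle x\rangle^{12}(\varphi'+\varphi_*'-\varphi-\varphi_*)^2dx\le CU^{12}\,8^j\min(1,4^jr^2\theta^2),$$
$$\int\langle x\rangle^4|\Delta_\theta\varphi|\,dx\le CU^4\min(1,4^jr^2\theta^2).$$
Furthermore,
$$r^\gamma\int\min(1,4^jr^2\theta^2)\beta\,d\theta\le C\lambda_jr^{\gamma+\nu}\le C\lambda_jU^4.$$

The first estimate, Itô's isometry and (21) yield
$$\mathbb EZ_j(s)^2\le C\int\langle x\rangle^{12}\,\mathbb E|Y_s^{j,x}|^2dx\le\frac{C8^j}N\int_0^s\lambda_je^{-2\lambda_j(s-u)}\,\mathbb Em_{16}(\mu_u)\,du\le\frac{C\mathfrak m\,8^j}N.$$
On the other hand, the definition of $M$ gives
$$Y_s^{j,x}=\langle\varphi,\mu_s\rangle-e^{-\lambda_js}\langle\varphi,\mu_0\rangle-\int_0^se^{-\lambda_j(s-u)}\Big(\lambda_j\langle\varphi,\mu_u\rangle+\tfrac12\langle A\varphi,\mu_u\otimes\mu_u\rangle\Big)du.$$
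The second estimate then yields
$$Z_j(s)\le C\Big(m_4(\mu_s)+m_4(\mu_0)+\int_0^s\lambda_je^{-\lambda_j(s-u)}m_8(\mu_u)\,du\Big).$$
Hence $\mathbb EZ_j(s)^2\le C\mathfrak m$, which completes the proof of (27).

Finally, (26), (27) and the Cauchy–Schwarz inequality give
$$\mathbb E\big[\mathbf 1_\Omega\,\zeta(\mu_t,f_t)\big]\le C\mathfrak m\sum_{j\ge0}2^{-j(2-\nu)}\min\big(1,2^{3j/2}N^{-1/2}\big).$$
Splitting the sum at $2^j=N^{1/3}$ bounds it by $C\varepsilon_N$. ∎

**Proof of Theorem A.**

*Part 1.* Put $t_i=\min(i,t)$. The triangle inequality and Theorem B give
$$\zeta(\mu_t,S_t\mu_0)\le C\sum_{0\le i<t}e^{-\lambda(t-t_{i+1})}\,\zeta\big(\mu_{t_{i+1}},S_{t_{i+1}-t_i}\mu_{t_i}\big).$$
A time shift of a Kac process is again a Kac process. By Proposition 8 and (22), the expectation of the sum is at most $C\mathfrak m\varepsilon_N$. Theorem B also bounds $\zeta(S_t\mu_0,f_t)$ by $Ce^{-\lambda t}\zeta(\mu_0,f_0)$.

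*Part 2.* Let $\psi\in C_b^2$. Both $|A\psi|$ and the $\theta$-integral in (21) are at most $C_\psi r^{\gamma+\nu}$, and $\gamma+\nu\le p_*$. By (22) and interpolation, for $t\le1$,
$$\mathbb E|\langle\psi,\mu_t^N-\mu_0^N\rangle|\le C_\psi\big(t^{2\delta/\gamma}+N^{-1/2}\big).$$
Thus $\mu_t^N\to f_0$ weakly in probability along any sequence with $N\to\infty$ and $t\to0$. By Lemma 1,
$$d(t_0):=\limsup_{N\to\infty}\ \sup_{t\le t_0}\mathbb E\zeta(\mu_t^N,f_t)\longrightarrow0\qquad(t_0\to0).$$
By (22), $\mathbb Em_{16}(\mu^N_{t_0})$ is bounded in $N$ for each $t_0>0$. Part 1, started at time $t_0$, therefore gives
$$\limsup_{N\to\infty}\ \sup_{t\ge0}\mathbb E\zeta(\mu_t^N,f_t)\le Cd(t_0).$$
Let $t_0\to0$.

*Part 3.* For $t\ge1$, apply Part 1 from time $1$ with $f=\mathcal M$, and use (22). For $t\le1$, use $\zeta\le1$.

*Part 4.* Constants may now depend on $m_{16}(f_0)$. Let $\bar v$ and $u^2$ be the mean and variance of $\mu_0^N$. Then $\mathbb E|\bar v|^2+\mathbb E(u^2-1)^2\le C/N$. Hence the event $\Omega'=\{|\bar v|\le1,\ \frac12\le u\le2\}$ has probability at least $1-C/N$. Since $W_2^2(\mu_t^N,f_t)\le2m_2(\mu_0^N)+2$, its complement contributes at most $CN^{-1/2}$.

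On $\Omega'$, conditionally on the initial velocities, $(V^i_{t/u^\gamma}-\bar v)/u$ is a Kac process. Its empirical measure $\tilde\mu_t$ lies in $\mathcal S$, and $\mathbb E[\mathbf 1_{\Omega'}m_{16}(\tilde\mu_0)]\le C$.

By (24), independence and the Cauchy–Schwarz inequality,
$$\mathbb E\sup_{\|\psi\|\le1}\langle\psi,\mu_0^N-f_0\rangle\le C\sum_j4^{-j}\Big(\frac1N\int\langle x\rangle^8\langle\varphi_{j,x}^2,f_0\rangle dx\Big)^{1/2}\le CN^{-1/2}\sum_j2^{-j/2}.$$
On $\Omega'$ we also have $|\langle\psi,\tilde\mu_0-\mu_0^N\rangle|\le C(|\bar v|+|u-1|)$ for $\|\psi\|\le1$. Thus $\mathbb E[\mathbf 1_{\Omega'}\zeta(\tilde\mu_0,f_0)]\le CN^{-1/2}$. Applying Part 1 conditionally gives
$$\mathbb E\big[\mathbf 1_{\Omega'}\,\zeta(\tilde\mu_{u^\gamma t},f_{u^\gamma t})\big]\le C\varepsilon_N.$$

By (1) and (3), $\zeta(f_0,f_h)\le Ch$. Theorem B then gives $\zeta(f_t,f_{t+h})\le Che^{-\lambda t}$. Hence $\zeta(f_{u^\gamma t},f_t)\le C|u-1|$ on $\Omega'$, uniformly in $t$. Finally,
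$$W_2^2(\mu_t^N,\tilde\mu_{u^\gamma t})\le|\bar v|^2+(u-1)^2.$$
Lemma 1 and the triangle inequality for $W_2$ finish the proof. ∎
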